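\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\KM}{K^{\mathrm M}}
\newcommand{\KMW}{K^{\mathrm{MW}}}
\newcommand{\HH}{\mathbf H}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\HI}{\mathbf{HI}}
\newcommand{\Maps}{\operatorname{Maps}}
\newcommand{\uMaps}{\underline{\mathrm{Maps}}}
\newcommand{\uAut}{\underline{\mathrm{Aut}}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
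\newcommand{\fa}{\mathfrak a}

\title{The motivic Whitehead theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Whitehead theorem for smooth varieties over an infinite perfect field of positive characteristic. We prove that a map between $\A^1$-connected smooth varieties is a motivic equivalence as soon as it induces an isomorphism of Voevodsky motives with integral coefficients. No condition on the $\A^1$-fundamental groups is needed. In particular, a smooth variety is $\A^1$-contractible if and only if it is $\A^1$-connected and has the motive of a point. It also follows that the complement of any closed embedding $\A^{n-2}\hookrightarrow\A^n$ has the $\A^1$-homotopy type of the punctured plane. The Whitehead theorem in this form is false over the real numbers. Over the complex numbers, we reduce it to a weak form of the Bass--Tate conjecture.
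\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we compare the $\A^1$-homotopy type of a smooth variety with its motive, and we show that in positive characteristic the motive detects equivalences. Unless we say otherwise, the base field $k$ in the introduction is infinite and perfect of characteristic $p>0$.

Whitehead's theorem says that a homology equivalence between simply connected spaces is a homotopy equivalence. Some condition on the fundamental group is necessary, since there are acyclic manifolds that are not contractible. A motivic version of the theorem is especially useful, because the motive of a variety can be computed from a stratification, while its homotopy type usually cannot. For example, Hoyois, Krishna and {\O}stv{\ae}r showed that the Koras--Russell threefolds of the first kind are stably contractible \cite{HKO}, and it took a separate geometric argument of Dubouloz and Fasel to show that they are $\A^1$-contractible \cite{DF}.

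The known motivic Whitehead theorems all restrict the fundamental group. Morel's Hurewicz theorem treats $\A^1$-simply connected spaces \cite{Mor12}, and Asok, Bachmann and Hopkins treat nilpotent spaces \cite{ABH}, building on \cite{AFH}. The passage from $\A^1$-homology to motives was studied by Bachmann and Yakerson \cite{Bac18,BY,Bac23}. These restrictions are serious. An $\A^1$-connected smooth proper variety of positive dimension is never $\A^1$-simply connected \cite{AM}, and the fundamental group of the plane minus two points is not nilpotent (Remark~\ref{rem:two-points}). Moreover, the fundamental group is often the very thing one wants to find. This leaves open whether an $\A^1$-connected smooth variety can be acyclic without being contractible, and more generally whether any restriction is needed for such varieties.

We show that none is needed in positive characteristic. For every map $f\colon X\to Y$ between $\A^1$-connected smooth $k$-varieties, we prove in Theorem~\ref{thm:main} that
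\begin{equation}\label{eq:main}
f\text{ is a motivic equivalence}\iff M(f)\text{ is an isomorphism in }\DM(k,\Z).
\end{equation}
Thus a smooth variety is $\A^1$-contractible exactly when it is $\A^1$-connected and its motive is $\Z$, see Corollary~\ref{cor:contractible}. For every closed embedding $i\colon\A^{n-2}\hookrightarrow\A^n$ we obtain a motivic equivalence
\[
\A^n-i(\A^{n-2})\simeq\A^2-0,
\]
see Corollary~\ref{cor:complement}. In characteristic $p$, therefore, no $\A^1$-homotopy invariant of the complement can show that such an embedding is not rectifiable. This applies in particular to the invariant that Wendt and Wittich introduced for $n=3$ \cite{WW}.

\begin{rem}
The equivalence \eqref{eq:main} fails over $\mathbf R$, see Remark~\ref{rem:real}. We do not prove it over $\mathbf C$. There our argument gives it only under an unproved hypothesis on Milnor K-theory, see Remark~\ref{rem:char0}. Finite base fields are also excluded.
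\end{rem}

To prove \eqref{eq:main}, we study the group ring of $G=\pi_1^{\A^1}(X)$ in the category of strictly $\A^1$-invariant sheaves. Because $X$ is a smooth variety, the $n$th power of the augmentation ideal is a quotient of an $n$-fold $\Gm$-suspension. By Levine's work on the slice filtration \cite{Lev08,Lev11}, its sections over a field are built from Milnor--Witt symbols whose length grows with $n$. A counting argument in the style of Tsen and Lang shows that long symbols vanish over fields of bounded transcendence degree over $\F_p$. So if $k$ has finite transcendence degree, then $G$ behaves like a nilpotent group on schemes of any bounded dimension, see Theorem~\ref{thm:series}. This is enough to run an argument like that of Dror in topology \cite{Dror}. The case of a general $k$ follows by descending to a subfield.

\subsubsection*{Notation and terminology}
From now on $k$ is an infinite perfect field, of any characteristic. Sheaves are Nisnevich sheaves on smooth $k$-schemes, and we evaluate them on essentially smooth schemes by taking colimits. A \emph{function field} is a finitely generated extension of $k$, and its \emph{dimension} is its transcendence degree over $k$. A sheaf \emph{vanishes in dimension $\le t$} if it vanishes on all smooth schemes of dimension at most $t$.

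We write $\HH(k)$ for the $\infty$-category of motivic spaces, that is, of $\A^1$-invariant sheaves of spaces. A smooth scheme is viewed in $\HH(k)$ through its motivic localization, and $\pi_i$ denotes homotopy sheaves. A sheaf of groups $G$ is \emph{strongly invariant} if $BG$ is a motivic space, and an abelian sheaf $M$ is \emph{strictly invariant} if all the $K(M,n)$ are motivic spaces. We use the following results of Morel throughout, see \cite{Mor04,Mor05,Mor12} and also \cite{Bac24}.

\begin{itemize}
\item[(M1)] For a pointed motivic space, $\pi_1$ is strongly invariant and the higher $\pi_i$ are strictly invariant. A strongly invariant abelian sheaf is strictly invariant. Sections of a strongly invariant sheaf $G$ are determined by their values at generic points. For any pointed sheaf of spaces $\sZ$, the sheaf $\uMaps_*(\sZ,G)=\pi_1\uMaps_*(\sZ,BG)$ is strongly invariant. For $\sZ=\Gm$ it is the \emph{contraction} $G_{-1}$.
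\item[(M2)] The category $\SH^{S^1}(k)$ of motivic $S^1$-spectra has a nondegenerate $t$-structure defined by homotopy sheaves. Suspension spectra are connective, and so are smash products of connective spectra. The heart $\HI(k)$ is the category of strictly invariant sheaves, and its inclusion into abelian sheaves is exact. We write $\otimes$ for its tensor product. The functor $\Omega_{\Gm}$ is $t$-exact and induces contraction on the heart.
\item[(M3)] For $n\ge1$ we have $\pi_0\Sigma^\infty\Gm^{\wedge n}=\KMW_n$, the sheaf of Milnor--Witt K-theory. Its sections over a field are generated by the symbols $[a_1]\cdots[a_n]$. Moreover $\KMW_2=\pi_1(\A^2-0)$ is the free strongly invariant sheaf of groups on $\Gm\wedge\Gm$.
\item[(M4)] A motivic space is connected if its $\pi_0$ is a point on every function field. If $V$ is a dense open subscheme of a smooth variety $X$, then $X/V$ is connected \cite[Lemmas 6.1.3 and 6.1.4]{Mor05}.
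\end{itemize}

Since $k$ is perfect, $X-V$ can be stratified by smooth subschemes with trivial normal bundles. By homotopy purity \cite{MV}, the space $X/V$ is then built by finitely many cofiber sequences from spaces $(S^1\wedge\Gm)^{\wedge c}\wedge W_+$, with $W$ smooth and $c\ge1$.

\section{Highly effective sheaves vanish in low dimensions}

An $S^1$-spectrum is \emph{$n$-effective} if it lies in the localizing subcategory generated by the spectra $\Sigma^\infty(X_+\wedge\Gm^{\wedge n})$ with $X$ smooth. We call the field $k$ \emph{small} if it satisfies the following two conditions:
\begin{itemize}
\item $[-1]^2=0$ in $\KMW_2(k)$;
\item for every $t$ there is an $N\ge1$ such that $\KMW_N(L)=0$ for all function fields $L$ of dimension at most $t$.
\end{itemize}
The main result of this section transfers the second condition to all highly effective spectra.

\begin{thm}\label{thm:vanishing}
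Let $k$ be small. For every $t\ge0$ there is an integer $n(t)$ with the following property: if $E\in\SH^{S^1}(k)$ is connective and $n(t)$-effective, then $\pi_0E$ vanishes in dimension $\le t$.
\end{thm}

We first check that small fields exist. Bass and Tate asked whether the Milnor K-groups of a field are torsion above its Kronecker dimension \cite{BT}. A much weaker bound is enough for us. We obtain it from the count used in the Tsen--Lang theorem \cite{Lang}.

\begin{prop}\label{prop:small}
An infinite perfect field of finite transcendence degree over $\F_p$ is small.
\end{prop}

\begin{proof}
Let $F$ be a field of transcendence degree at most $d$ over $\F_p$. Put $m=2\cdot3^d+1$ and $N=m+d+2$. We show that $\KMW_N(F)=0$. We may assume that $F$ is generated by finitely many elements $z_1,\dots,z_s$.

Let $R_e\subset F$ be the $\F_p$-span of the monomials of degree at most $e$ in the $z_i$, and let $h(e)=\dim R_e$. For large $e$ the function $h$ is a polynomial of degree at most $d$. Hence
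\[
m\,h(e)>2\,h(3e)\qquad\text{for }e\gg0.
\]
Fix such an $e$. Let $\Gamma_e\subset\KM_m(F)$ be the subgroup generated by the symbols with entries in $R_e-0$. It is finitely generated, since $R_e$ is finite.

Let $a_1,\dots,a_m\in R_e-0$. The equation
\[
a_1x_1^2+\dots+a_mx_m^2=0,\qquad x_i\in R_e,
\]
takes place in $R_{3e}$, so it is a system of $h(3e)$ quadratic forms in $m\,h(e)$ variables over $\F_p$. By the Chevalley--Warning theorem it has a nonzero solution. Put $y_i=x_i$ if $x_i\neq0$, and $y_i=1$ otherwise. A symbol vanishes if some of its entries add up to zero \cite[Lemma 1.3]{Milnor}, and so
\[
\{a_1y_1^2,\dots,a_my_m^2\}=0.
\]
Expanding by multilinearity gives $\{a_1,\dots,a_m\}\in2\Gamma_e$. Thus $\Gamma_e=2\Gamma_e$, and $\Gamma_e$ is finite. The union of the groups $\Gamma_e$ is $\KM_m(F)$, which is therefore torsion.

The group $\KM_{d+2}(F)$ is divisible. For primes $\ell\ne p$ this follows from the norm residue theorem \cite{Voe}, since $F$ has $\ell$-cohomological dimension at most $d+1$. For the prime $p$ it follows from the injection $\KM_{d+2}(F)/p\to\Omega_F^{d+2}=0$ \cite[Theorem 2.1]{BK}. The tensor product of a torsion group and a divisible group is zero, so $\KM_n(F)=0$ for $n\ge N$.

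Since $\KMW_*/\eta=\KM_*$, we now have $\KMW_N(F)=\eta^{d+2}\KMW_{N+d+2}(F)$. It remains to see that
\[
\eta^{d+2}[b_1]\cdots[b_{d+2}]=\prod_{i}(\langle b_i\rangle-1)
\]
is zero in $\KMW_0(F)=GW(F)$. This element has rank zero, and its Witt class is, up to sign, a bilinear Pfister form of dimension $2^{d+2}$. The form is isotropic because $F$ is a $C_{d+1}$-field \cite{Lang}, so it is metabolic. Hence the element is zero. The same last step, starting from $\KM_2(\F_p)=0$, gives $\KMW_2(\F_p)=0$. In particular $[-1]^2=0$.
\end{proof}

The proof of Theorem~\ref{thm:vanishing} rests on two theorems of Levine \cite[Theorems 7.1.1 and 7.4.2]{Lev08}:
\begin{itemize}
\item[(L1)] For a function field $L$, the zeroth slice of $E\in\SH^{S^1}(k)$ has sections $(s_0E)(L)\simeq|E(\hat\Delta^\bullet_L)|$. Here $\hat\Delta^m_L$ is the semilocalization of the algebraic simplex at its vertices.
\item[(L2)] If $E$ is $(n+1)$-effective, then $\Omega_{\Gm}E$ is $n$-effective.
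\end{itemize}

\begin{lem}\label{lem:rational}
Let $E$ be connective and $1$-effective, let $M=\pi_0E$, and let $L$ be a function field. For every $x\in M(L)$ there is an $s\in M(L(T))$, regular at $T=0$ and $T=1$, with $s(0)=0$ and $s(1)=x$.
\end{lem}

\begin{proof}
The homotopy groups of $E(\hat\Delta^m_L)$ inject into those at the generic point \cite[Section 5]{CTHK}. So these spectra are connective. As $s_0E=0$, it follows from (L1) that the difference of the two face maps
\[
\pi_0\bigl(E(\hat\Delta^1_L)\bigr)\to\pi_0(E(L))=M(L)
\]
is surjective. Hence $x=s(1)-s(0)$ for some $s\in M(\hat\Delta^1_L)$, and we subtract the constant $s(0)$ from $s$.
\end{proof}

We recall Morel's residues and transfers \cite[Sections 4.2 and 5.1]{Mor12}. For $M\in\HI(k)$ there is an exact sequence
\begin{equation}\label{eq:milnor}
0\to M(L)\to M(L(T))\xrightarrow{(\partial_P)}\bigoplus_PM_{-1}(L(P))\to0,
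\end{equation}
where $P$ runs over the closed points of $\A^1_L$. The transfers $\tau_P\colon M_{-1}(L(P))\to M_{-1}(L)$ are defined by the reciprocity law
\begin{equation}\label{eq:reciprocity}
\partial_\infty+\sum_P\tau_P\partial_P=0.
\end{equation}
With the uniformizer $-1/T$ at infinity, $\tau_P$ is the identity for rational $P$.

Suppose that $M$ is itself a contraction. The groups $M_{-j}(L)$ form a graded module over $\KMW_{\ge0}(L)$. Let $s\in M_{-1}(L(T))$ and $u\in L(T)^\times$, and put $\epsilon=-\langle-1\rangle$. If $u$ is a unit at $P$, then
\[
\partial_P([u]s)=\epsilon[u(P)]\partial_P(s).
\]
If $s$ is regular at $P$, then $\partial_P([u]s)=\partial_P([u])s(P)$. The first formula shows that the transfers commute with multiplication by symbols from $L$, up to a power of $\epsilon$. The next argument follows Levine's description of the slice filtration by symbols and transfers \cite{Lev11,Lev13}.

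\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Choose $N$ such that $\KMW_N$ vanishes on function fields of dimension at most $t$, and put $n=n(t)=N+2$. Let $M=\pi_0E$. For $0\le j<n$, the spectrum $\Omega^j_{\Gm}E$ is connective and $1$-effective by (L2). So Lemma~\ref{lem:rational} applies to $M_{-j}$.

Let $2\le j<n$ and $x\in M_{-j}(L)$, and choose $s$ as in that lemma. Put $u=(T-1)/T$ and apply \eqref{eq:reciprocity} to $[u]s\in M_{-j+1}(L(T))$. The residue at $1$ is $x$. The residue at $0$ vanishes because $s(0)=0$, and the residue at $\infty$ vanishes because $u(\infty)=1$. Therefore
\begin{equation}\label{eq:step}
x=-\sum_{P\ne0,1}\tau_P\bigl(\epsilon[u(P)]\,\partial_P(s)\bigr),
\qquad\partial_P(s)\in M_{-j-1}(L(P)).
\end{equation}

Start with $j=2$ and apply \eqref{eq:step} again to each $\partial_P(s)$, and so on, $n-2$ times in all. At each step we move the symbols inside the transfers. This writes every element of $M_{-2}(L)$ as a sum of iterated transfers of elements $\alpha\cdot y$, where
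\[
\alpha\in\KMW_{n-2}(L'),\qquad y\in M_{-n}(L'),
\]
and $L'$ is a finite extension of $L$. If $L$ has dimension at most $t$, then so does $L'$, and $\alpha=0$. Hence $M_{-2}$ vanishes on all function fields of dimension at most $t$.

For such a field $L$, the sequence \eqref{eq:milnor} now shows that every element of $M_{-1}(L(T))$ is constant. By Lemma~\ref{lem:rational}, this forces $M_{-1}(L)=0$. Repeating the argument once more gives $M(L)=0$, and we conclude by (M1).
\end{proof}

\section{The $\A^1$-fundamental group of a smooth variety}

We call a sheaf of sets $B$ \emph{birational} if it is $\A^1$-invariant and $B(X)\to B(V)$ is bijective for every dense open subscheme $V$ of a smooth scheme $X$. A strongly invariant sheaf of groups $G$ is \emph{effective} if every homomorphism from $G$ to a birational sheaf of groups is trivial.

Birational sheaves are closed under limits, and $\uMaps(S,B)$ is birational for any sheaf $S$ if $B$ is. It follows that $\uAut(B)$ is birational. So every action of an effective group on a birational sheaf is trivial.

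\begin{lem}\label{lem:effective}
The fundamental group of an $\A^1$-connected smooth variety $X$ is effective.
\end{lem}

\begin{proof}
Let $B$ be a birational sheaf of groups. A $B$-torsor on a smooth scheme has a section on a dense open subscheme. This section extends uniquely on each member of a trivializing cover, and hence it extends globally. So all $B$-torsors are trivial, and $B$ is strongly invariant. Conjugacy classes of homomorphisms $\pi_1X\to B$ correspond to $B$-torsors on $X$. Thus the trivial homomorphism is the only one.
\end{proof}

Here is the structure theorem that will take the place of nilpotence.

\begin{thm}\label{thm:series}
Let $k$ be small and let $G$ be effective. There are strongly invariant normal subgroups
\[
G=D_1\supset D_2\supset\dots\supset D\supset C\supset Z\supset1
\]
of $G$ with the following properties:
\begin{enumerate}
\item the sheaves $D_n/D_{n+1}$, $D/C$, $C/Z$ and $Z$ are abelian and strictly invariant;
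\item for $n\ge n(t)$, the sheaves $D_n$ and $D$ agree on smooth schemes of dimension at most $t$.
\end{enumerate}
\end{thm}

We need some closure properties of strongly invariant sheaves. The first ones are standard, see \cite[Section 3.1]{AFH}.

\begin{lem}\label{lem:closure}
Let $G$ be strongly invariant.
\begin{enumerate}
\item A subgroup $K\subset G$ is strongly invariant if $G/K$ is $\A^1$-invariant. This applies to the kernel of a homomorphism from $G$ to an $\A^1$-invariant sheaf of groups.
\item An extension $G'$ of $G$ by a strongly invariant sheaf $K$ is strongly invariant.
\item The center $Z(G)$ and the quotient $G/Z(G)$ are strongly invariant.
\end{enumerate}
\end{lem}

\begin{proof}
In a fiber sequence of sheaves of spaces with connected base, the total space is $\A^1$-invariant if the fiber and the base are \cite[Lemma 2.2.10]{AWW}. For (1) and (2), apply this to $G/K\to BK\to BG$ and to $BK\to BG'\to BG$. The statement on kernels follows because a subsheaf of an $\A^1$-invariant sheaf is $\A^1$-invariant. The center is the kernel of $G\to\uAut(G)$, so it is strongly invariant, and hence strictly invariant. For the quotient, use $BG\to B(G/Z(G))\to K(Z(G),2)$.
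\end{proof}

The next lemma is closely related to the surjectivity of the Hurewicz map, on which see \cite{CH}, \cite{WW} and \cite{Epic}. We prove it by Choudhury's method for $\pi_0$ of homogeneous spaces \cite{Cho}.

\begin{lem}\label{lem:image}
The image of a homomorphism $\varphi\colon G\to H$ of strongly invariant sheaves of groups is strongly invariant.
\end{lem}

\begin{proof}
Let $\Phi$ be the fiber of $BG\to BH$. It is a pointed $1$-truncated motivic space, and $\pi_0\Phi$ is the coset sheaf $Q=H/\varphi(G)$. By Lemma~\ref{lem:closure}(1), it is enough to show that $Q$ is $\A^1$-invariant.

We claim that $Q(X)\to Q(V)$ is injective when $V\subset X$ is dense open. The question is local on $X$, so we may assume that two given sections lift to $H(X)$. After a translation, one of them is the base point and the other comes from a map $g\colon X\to\Phi$. If they agree on $V$, then $g$ is null at the generic points of $X$. After shrinking $V$, the map $g$ factors through a pointed map $X/V\to\Phi$. Since $X/V$ is connected by (M4), the class of $g$ in $Q(X)$ is the base point. This proves the claim.

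By the claim, we only need to show that a section $s\in Q(\A^1_L)$ is constant, for $L$ a function field. The lifts of $s$ to $\Phi$ form a Nisnevich gerbe on the curve $\A^1_L$. This gerbe has an object over a dense open subscheme, and one over the henselization at each remaining point. These objects are isomorphic over the fraction fields of the henselizations, so they glue. Thus $s$ lifts to $\Phi(\A^1_L)\simeq\Phi(L)$, and it is constant.
\end{proof}

For a sheaf of groups $G$, let $A=\pi_0\Sigma^\infty G_+$ be its group ring in $\HI(k)$, and let $\fa\subset A$ be the augmentation ideal. A \emph{$G$-module} is a strictly invariant sheaf with an additive action of $G$, or equivalently an $A$-module in $\HI(k)$. For such a module $M$, we write $\fa^nM$ for the image of $\fa^{\otimes n}\otimes M\to M$.

\begin{prop}\label{prop:nakayama}
Let $k$ be small, $G$ effective, and $M$ a $G$-module. For $n\ge n(t)$, the sheaf $\fa^nM$ vanishes in dimension $\le t$. In particular, $M=\fa M$ implies $M=0$.
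\end{prop}

\begin{proof}
We start with a general observation:
\begin{equation}\label{eq:birational}
\text{a strongly invariant sheaf $B$ with $B_{-1}=1$ is birational.}
\end{equation}
Indeed, let $\sY$ be the classifying space of $B$. For every pointed $\sZ$, the space
\[
\Maps_*(S^1\wedge\Gm\wedge\sZ,\sY)\simeq\Maps_*(\sZ,B_{-1})
\]
is contractible. By homotopy purity, so is $\Maps_*(X/V,\sY)$ for $V\subset X$ dense open. This is the fiber of $\sY(X)\to\sY(V)$ over the base point, and so $B(X)\simeq B(V)$.

Now let $B$ be the cokernel of the counit $\fa_{-1}\otimes\KMW_1\to\fa$. The counit becomes split surjective after contraction, and contraction is exact. Hence $B_{-1}=0$, and $B$ is birational. The quotient map $\fa\to B$ corresponds to a pointed map of sheaves of sets $c\colon G\to B$. As $G$ is effective, it acts trivially by translations on the birational sheaf $\uMaps(G,B)$. So $c$ is constant, which means that $B=0$.

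Thus $\fa$ is a quotient of $\fa_{-1}\otimes\KMW_1$. It follows that $\fa^nM$ is a quotient of
\[
M'\otimes\KMW_n=\pi_0(M'\wedge\Gm^{\wedge n}),\qquad M'=(\fa_{-1})^{\otimes n}\otimes M.
\]
The spectrum $M'\wedge\Gm^{\wedge n}$ is connective and $n$-effective, so Theorem~\ref{thm:vanishing} applies.
\end{proof}

To pass from $G$-modules to $G$ itself, we let $G$ act by conjugation on its contraction. The following lemma uses the fact that a pointed word in two units only depends on their symbol. Asok makes systematic use of this fact in his study of the fundamental groups of spheres \cite{Asok}.

\begin{lem}\label{lem:contraction}
Suppose that $[-1]^2=0$ in $\KMW_2(k)$. For every strongly invariant $G$, the sheaf $G_{-1}$ is nilpotent of class at most $2$.
\end{lem}

\begin{proof}
Let $x,y,z\in G_{-1}(X)$, viewed as pointed maps $X_+\wedge\Gm\to G$. The iterated commutator
\[
w(a,b,c)=[[x(a),y(b)],z(c)]
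\]
is trivial when one of $a,b,c$ equals $1$. So it defines a pointed map $X_+\wedge\Gm^{\wedge3}\to G$. By (M1) and (M3), $w$ depends on any two of its variables through their symbol in $\KMW_2$, and this dependence is a homomorphism. Using the relation $[a][a]=[-1][a]$ twice, we get
\[
w(a,a,a)=w(-1,a,a)=w(-1,-1,a)=1.
\]
This says that $[[x,y],z]=1$ in $G_{-1}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
Let
\[
D_n=\ker\bigl(G\to(A/\fa^n)^\times\bigr),\qquad D=\ker(G\to A^\times).
\]
These normal subgroups are strongly invariant by Lemma~\ref{lem:closure}(1). Property (2) is Proposition~\ref{prop:nakayama} for $M=A$. The map $g\mapsto g-1$ is a homomorphism $D_n\to\fa^n/\fa^{n+1}$ with kernel $D_{n+1}$. So $D_n/D_{n+1}$ is strictly invariant, by Lemma~\ref{lem:image}.

Let $W$ be the center of $G_{-1}$. By Lemmas \ref{lem:closure}(3) and~\ref{lem:contraction}, both $W$ and $G_{-1}/W$ are $G$-modules under conjugation. The subgroup $D$ acts trivially on every $G$-module. Hence there is a homomorphism
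\[
D\to\uMaps(G_{-1},W),\qquad g\mapsto(x\mapsto gxg^{-1}x^{-1}),
\]
whose target is strictly invariant. Let $C$ be its kernel, the subgroup of $D$ that acts trivially on $G_{-1}$. Then $C$ is strongly invariant and normal in $G$, and $D/C$ is strictly invariant by Lemma~\ref{lem:image}.

Let $Z$ be the center of $C$ and put $B=C/Z$. By Lemma~\ref{lem:closure}(3), $Z$ is strictly invariant and $B$ is strongly invariant. It remains to show that $B$ is abelian.

We first note that $C_{-1}=Z_{-1}$. Let $\gamma\in C_{-1}(X)\subset C(X\times\Gm)$, let $(v,u)\colon Y\to X\times\Gm$ be a morphism, and let $c\in C(Y)$. By the definition of $C$, the sections $c$ and $(v\times\mathrm{id})^*\gamma$ commute over $Y\times\Gm$. Restricting to the graph of $u$ shows that $c$ commutes with $(v,u)^*\gamma$. So $\gamma$ is central.

Next, $C_{-1}\to B_{-1}$ is an epimorphism, because (M2) gives $H^1(X\times\Gm,Z)=0$ for henselian local $X$. Therefore $B_{-1}=1$, and $B$ is birational by \eqref{eq:birational}. Since $G$ is effective, it acts trivially on $B$ by conjugation. In particular $B$ is abelian.
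\end{proof}

\begin{cor}\label{cor:nilpotent}
Let $k$ be small, $X$ an $\A^1$-connected smooth variety, and $L$ a function field of dimension at most $t$. Then $(\pi_1X)(L)$ is nilpotent of class at most $4n(t)$.
\end{cor}

\begin{proof}
The group $G=\pi_1X$ is effective by Lemma~\ref{lem:effective}. It acts trivially on each $D_n/D_{n+1}\subset\fa^n/\fa^{n+1}$, and $D_{n(t)}(L)=D(L)$. Filter each of the three $G$-modules $D/C$, $C/Z$ and $Z$ by the powers of $\fa$, and use Proposition~\ref{prop:nakayama}.
\end{proof}

\begin{rem}\label{rem:two-points}
The sheaf $\pi_1X$ itself need not be nilpotent, over any field. Let $X$ be the complement of two rational points in $\A^2$. It is a wedge of two copies of $\A^2-0$, so $\pi_1X$ is freely generated by two pointed maps $x,y\colon\Gm\wedge\Gm\to\pi_1X$. The unitriangular $r\times r$ matrices with $(i,j)$ entry in $\KMW_{2(j-i)}$ form a strongly invariant sheaf, by Lemma~\ref{lem:closure}(2). Map $\pi_1X$ to it by
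\[
x(a,b)\mapsto1+[a][b]e_{12},\qquad y(a,b)\mapsto1+[a][b](e_{23}+\dots+e_{r-1,r}).
\]
Take the iterated commutator of $x$ with $r-2$ copies of $y$, all in independent variables. Up to sign, its corner entry is the symbol of $2r-2$ independent variables, which is not zero.
\end{rem}

\section{A Whitehead theorem without nilpotence}

We can now prove the Whitehead theorem over small fields. It does not require the spaces to be varieties, or to satisfy any finiteness condition.

\begin{thm}\label{thm:whitehead}
Let $k$ be small. Let $f\colon\sX\to\sY$ be a map of pointed connected motivic spaces with effective fundamental groups. If $\Sigma^\infty f$ is an equivalence in $\SH^{S^1}(k)$, then $f$ is an equivalence.
\end{thm}

For the rest of this section we keep the hypotheses of the theorem. We write $G=\pi_1\sX$ and $H=\pi_1\sY$, and we let $\Phi$ be the fiber of $f$.

\begin{lem}\label{lem:acyclic}
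We have $\Sigma^\infty\Phi=0$. In particular, every pointed map $\Phi\to K(M,n)$ with $M\in\HI(k)$ and $n\ge0$ is null.
\end{lem}

\begin{proof}
Since $\sY$ is connected, it is the classifying space of $\Omega\sY$ in Nisnevich sheaves, and $\sX$ is the homotopy quotient of $\Phi$ by $\Omega\sY$. The ring spectrum $R=\Sigma^\infty(\Omega\sY)_+$ is connective, and $\pi_0R$ is the group ring of $H$. Let $Q$ be the cofiber of $\Sigma^\infty\Phi_+\to\mathbf 1$. It is a connective $R$-module, and
\[
\mathbf 1\otimes_RQ\simeq\operatorname{cofib}(\Sigma^\infty\sX_+\to\Sigma^\infty\sY_+)=0.
\]
Suppose that $Q\neq0$, and let $M=\pi_iQ$ be its lowest nonzero homotopy sheaf. Then $\pi_i(\mathbf 1\otimes_RQ)=M/\fa M$, where $\fa$ is the augmentation ideal of $H$. So $M=\fa M$, which contradicts Proposition~\ref{prop:nakayama}.
\end{proof}

\begin{lem}\label{lem:surjective}
The homomorphism $G\to H$ is an epimorphism. Equivalently, $\Phi$ is connected.
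\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:series} to $H$. The quotient of $H$ by each term of the series is strongly invariant. For $H/D_n$ this follows by induction from Lemma~\ref{lem:closure}(2). It then holds for $H/D$, because on the small Nisnevich site of any given smooth scheme this sheaf agrees with $H/D_n$ for large $n$. The remaining quotients are again extensions.

We show that $G$ maps onto each of these quotients, starting with $H/D_1=1$. Let $N'\subset N$ be consecutive terms of the series, and suppose that $G\to H/N$ is an epimorphism. Put $M=N/N'$, and let $G'$ be the image of $G$ in $H/N'$. By Lemma~\ref{lem:image}, $G'$ is strongly invariant. Hence $M\cap G'=\ker(G'\to H/N)$ is strictly invariant. Since $H/N'=M\cdot G'$, there is an isomorphism of pointed sheaves
\[
(H/N')/G'\simeq M/(M\cap G').
\]
The right side is strictly invariant. The left side is a quotient of $\pi_0\Phi=H/\operatorname{im}(G)$. By Lemma~\ref{lem:acyclic} both sides are trivial, so $G\to H/N'$ is an epimorphism.

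This shows that $G$ maps onto every $H/D_n$. By Theorem~\ref{thm:series}(2), it maps onto $H/D$. Three more applications of the inductive step show that it maps onto $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:whitehead}]
Let $P=\pi_1\Phi$. By Lemmas \ref{lem:acyclic} and~\ref{lem:surjective}, every homomorphism from $P$ to a strictly invariant sheaf is zero. Apply Theorem~\ref{thm:series} to $G$. By induction the image of $P\to G$ lies in every $D_n$, and hence in $D$. It then lies in $C$, then in $Z$, and so it is trivial.

The exact sequence $\pi_2\sY\to P\to G$ now shows that $P$ is abelian. So $P$ is strictly invariant, and therefore zero. If $\pi_n\Phi$ were the lowest nonzero homotopy sheaf of $\Phi$, with $n\ge2$, the truncation map $\Phi\to K(\pi_n\Phi,n)$ would contradict Lemma~\ref{lem:acyclic}. Hence $f$ induces isomorphisms on all homotopy sheaves, and it is an equivalence.
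\end{proof}

\section{Comparison with motives}

Let $\SH(k)$ be the $\infty$-category of $\PP^1$-spectra, and $\DM(k)$ that of Voevodsky motives with integral coefficients. The goal of this section is our main theorem.

\begin{thm}\label{thm:main}
Let $k$ be an infinite perfect field of positive characteristic. Let $X$ and $Y$ be $\A^1$-connected smooth $k$-varieties, and let $f\colon X\to Y$ be a map in $\HH(k)$. The following are equivalent:
\begin{enumerate}
\item $f$ is an equivalence in $\HH(k)$;
\item $f$ becomes an equivalence in $\SH^{S^1}(k)$;
\item $f$ becomes an equivalence in $\SH(k)$;
\item $M(f)$ is an equivalence in $\DM(k)$.
\end{enumerate}
\end{thm}

The proof uses two more known results, both valid over perfect fields.
\begin{itemize}
\item[(B)] A bounded below $1$-effective object of $\SH^{S^1}(k)$ is zero if its image in $\SH(k)$ is zero. This was proved by Bachmann \cite[Section 4]{Bac23}, completing work of Bachmann and Yakerson \cite{BY}.
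\item[(D)] A homotopy module on which the Hopf map $\eta$ acts by zero comes from $\DM(k)$. This is a theorem of D\'eglise \cite[Theorem 1.3.4]{Deg}.
\end{itemize}
We use (D) in the same way as \cite{Bac18}.

\begin{prop}\label{prop:main-small}
The conclusion of Theorem~\ref{thm:main} holds over every small field.
\end{prop}

\begin{proof}
Each condition implies the next one, so we prove the converses. An $\A^1$-connected variety has a rational point, and we may assume that $f$ is pointed. Let $Q\in\SH^{S^1}(k)$ be the cofiber of $\Sigma^\infty f$, and let $E$ be its image in $\SH(k)$. Both are connective.

Assume (4), and suppose that $E\ne0$. Let $N_*$ be the lowest nonzero homotopy module of $E$, say in degree $i$. By (D) and adjunction, the canonical map $E\to\Sigma^i(N_*/\eta)$ is zero, since the motive of $E$ is zero. So $\eta\colon N_{n+1}\to N_n$ is an epimorphism for all $n$. On the other hand, for $n\ge0$ the sheaf $N_n$ is $\pi_0$ of the $S^1$-spectrum
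\[
\Sigma^{-i}\colim_m\Omega^m_{\Gm}\bigl(Q\wedge\Gm^{\wedge(n+m)}\bigr).
\]
This spectrum is connective by the choice of $i$, and $n$-effective by (L2). By Theorem~\ref{thm:vanishing}, $N_n$ vanishes on any given function field for large $n$. Hence $N_*=0$, a contradiction. This proves (3).

Assume (3). Since $X$ is $\A^1$-connected, the inclusion of its generic point is homotopic to the constant map. The same then holds for some dense open subscheme $V\subset X$. So $X_+\to X$ factors through $X/V$, and $\Sigma^\infty X$ is a retract of $\Sigma^\infty(X/V)$. By homotopy purity, $\Sigma^\infty X$ is $1$-effective. The same holds for $Y$, and hence for $Q$. Now (B) gives $Q=0$, which is (2).

Finally, (2) implies (1) by Lemma~\ref{lem:effective} and Theorem~\ref{thm:whitehead}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must show that (4) implies (1). The field $k$ is the filtered union of its infinite perfect subfields $k_0$ of finite transcendence degree over $\F_p$. These are small by Proposition~\ref{prop:small}. It suffices to descend the hypotheses to one of them.

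The generic point of any closed subvariety of $X$ is homotopic to the base point. By noetherian induction, $X$ has a finite stratification by smooth locally closed subschemes $V_i$ such that each inclusion $V_i\to X$ is homotopic to the constant map. Choose such a stratification for $Y$ as well.

We now use the continuity of $\HH$ and $\DM$, see \cite[Proposition C.7]{Hoy} and \cite[Theorem 11.1.24]{CD}. For large enough $k_0$, the pointed varieties, the stratifications, the homotopies and the map $f$ are all defined over $k_0$. Write $f_0\colon X_0\to Y_0$ for the resulting map. The cofiber of $M(f_0)$ is compact, so it vanishes after enlarging $k_0$.

Let $L$ be a function field over $k_0$. The map $X_0(L)\to(\pi_0X_0)(L)$ is surjective \cite[Section 2, Corollary 3.22]{MV}. Every $L$-point lies in a stratum, so this map is constant. Thus $X_0$ is $\A^1$-connected by (M4), and so is $Y_0$. By Proposition~\ref{prop:main-small}, $f_0$ is an equivalence. Hence so is its base change $f$.
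\end{proof}

\begin{rem}\label{rem:char0}
The characteristic was only used in Proposition~\ref{prop:small}. Consider the following weak form of the Bass--Tate conjecture, which we do not prove: for every $d$ there is an $m$ such that $\KM_m(F)$ is torsion for all fields $F$ of transcendence degree at most $d$ over $\mathbf Q$. If such a field contains $\sqrt{-1}$, then it has cohomological dimension at most $d+2$ and satisfies $[-1]^2=0$. By the norm residue theorem and the Milnor conjecture on quadratic forms, $\KM_{d+3}(F)$ is divisible and all $(d+3)$-fold Pfister forms are hyperbolic. Under this hypothesis, the end of the proof of Proposition~\ref{prop:small} shows that finitely generated extensions of $\mathbf Q(\sqrt{-1})$ are small. Theorem~\ref{thm:main} would then hold over every field containing $\mathbf Q(\sqrt{-1})$.
\end{rem}

\section{Consequences for affine geometry}

In this section $k$ is an infinite perfect field of positive characteristic.

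\begin{cor}\label{cor:contractible}
A smooth $k$-variety $X$ is $\A^1$-contractible if and only if it is $\A^1$-connected and $M(X)\to\Z$ is an equivalence.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to the structure morphism of $X$.
\end{proof}

The next statement lets one check motivic equivalences on the pieces of a stratification. The pieces themselves need not be $\A^1$-connected.

\begin{cor}\label{cor:gluing}
Let $f\colon X'\to X$ be a morphism of $\A^1$-connected smooth varieties. Let $W\subset X$ be a smooth closed subscheme of codimension $c$, and suppose that the scheme $W'=f^{-1}(W)$ is also smooth of codimension $c$. If $W'\to W$ and $X'-W'\to X-W$ induce equivalences of motives, then $f$ is a motivic equivalence.
\end{cor}

\begin{proof}
Since $f$ is transverse to $W$, it induces a map of Gysin triangles with target
\[
M(X-W)\to M(X)\to M(W)(c)[2c].
\]
So $M(f)$ is an equivalence, and Theorem~\ref{thm:main} applies.
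\end{proof}

For example, let $X'$ be the affine modification of $X$ along a smooth divisor $W$, with smooth center $S\subset W$. Then $X'-W'=X-W$, and $W'$ is an affine bundle over $S$. If $X$ and $X'$ are $\A^1$-connected and $M(S)\to M(W)$ is an equivalence, then $X'\to X$ is a motivic equivalence. See \cite{DPO} for earlier criteria for the contractibility of affine modifications.

\begin{cor}\label{cor:complement}
Let $W\subset\A^n$ be a smooth closed subvariety of codimension $2$ such that $M(W)\to\Z$ is an equivalence, for example any embedded copy of $\A^{n-2}$. Then $\A^n-W$ is motivically equivalent to $\A^2-0$. In particular, its fundamental group is $\KMW_2$.
\end{cor}

\begin{proof}
Put $U=\A^n-W$, and let $L$ be a function field. The lines that join a point of $U(L)$ to $W_L$ sweep out a set of dimension at most $n-1$. As $L$ is infinite, $U(L)$ is nonempty, and any two of its points are joined by a chain of two lines in $U_L$; compare \cite{FD} for $n=3$. So $U$ is $\A^1$-connected. The same argument applies to $\A^2-0$.

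The hypothesis on the motive gives $\operatorname{Pic}(W)=0$, so the normal bundle of $W$ has trivial determinant. By Serre's construction, $W$ is the zero scheme of a section of a rank $2$ vector bundle on $\A^n$. This bundle is trivial by the Quillen--Suslin theorem. Hence $W$ is the scheme-theoretic fiber over $0$ of a morphism $g\colon\A^n\to\A^2$. In the induced map of Gysin triangles, both
\[
M(\A^n)\to M(\A^2)\qquad\text{and}\qquad M(W)(2)[4]\to\Z(2)[4]
\]
are equivalences. So $g\colon U\to\A^2-0$ induces an equivalence of motives, and we conclude by Theorem~\ref{thm:main}.
\end{proof}

Over algebraically closed fields of characteristic not $2$, Wendt and Wittich attach to an embedding $\A^1\hookrightarrow\A^3$ the first $\A^1$-homology sheaf of the universal abelian covering of its complement \cite{WW}. By Corollary~\ref{cor:complement}, in positive characteristic this covering is $\A^1$-simply connected. So their invariant always vanishes there.

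\begin{rem}\label{rem:real}
Shastri found a closed embedding $\A^1_{\mathbf R}\hookrightarrow\A^3_{\mathbf R}$ whose real points form a trefoil knot \cite{Sha}. Let $U$ be its complement. The proof of Corollary~\ref{cor:complement} gives a morphism of $\A^1$-connected varieties $U\to\A^2-0$ that induces an equivalence of motives. It is not a motivic equivalence, because the fundamental group of $U(\mathbf R)$ is not abelian. So Theorem~\ref{thm:main} needs some hypothesis on the base field.
\end{rem}

\end{document}
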